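\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\KK}{\mathbb K}
\newcommand{\bG}{\mathbf G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bN}{\mathbf N}
\newcommand{\bM}{\mathbf M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\SO}{\mathrm{SO}}
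\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\rk}{\mathrm{rk}^{(2)}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Uniform multiplicity bounds for rational rotations]{Families of $p$-adic differential operators and uniform multiplicity bounds for rational rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $z$ be a linear combination of $k$ rotations of the two-sphere with rational entries. We prove that the eigenvalues of $z$ on the spherical harmonics of any degree have multiplicity bounded in terms of $k$ alone. The only exceptions are the boundedly many eigenvalues that already occur in the regular representation. We deduce this from an approximation theorem for $\ell^2$-ranks by highest weight representations of a semisimple group, whose error term depends on the number of group elements involved but not on the elements themselves. The estimates of Fu and of Guerrero S\'anchez and Souza depend on the operator, because they come from a computation in an Iwasawa algebra, where group elements do not move in analytic families. We work instead in a ring of differential operators of infinite order, where the group elements, the coefficients and the highest weight all vary over one affinoid.
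\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this article is to show that the eigenvalue multiplicities of an operator built from rational rotations of the sphere are controlled by the number of rotations and by nothing else.

Let $\cH_n$ be the space of spherical harmonics of degree $n$ on $S^2$, which has dimension $2n+1$. Given $\gamma_1,\dots,\gamma_k\in\SO_3(\R)$ and $c_1,\dots,c_k\in\C$, the element
\begin{equation}\label{z}
z=c_1\gamma_1+\dots+c_k\gamma_k
\end{equation}
of the group ring acts on every $\cH_n$. The best known examples are the Hecke operators of Lubotzky, Phillips and Sarnak \cite{LPS}. The spectra of general self-adjoint elements were studied by Gamburd, Jakobson and Sarnak \cite{GJS}. Their experiments point to random matrix statistics for generic $z$ and to Poisson statistics for arithmetic $z$, so one expects repeated eigenvalues to be scarce.

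There is one evident source of large multiplicities. Let $\Gamma$ be the group generated by the $\gamma_i$, and call $t\in\C$ \emph{exceptional} for $z$ if $z-t$ has a non-zero kernel on $\ell^2(\Gamma)$. For instance, the eigenvalues of a rotation of finite order are exceptional, and their multiplicities grow linearly with $n$. If $\Gamma$ is free and $z$ is not a scalar there are no exceptional values, by a theorem of Linnell \cite{Li}. Our first result is the following.

\medskip
{\bf Theorem A.} {\em For every $k\geq 1$ there is a constant $C(k)$ with the following property. Let $z$ be as in \eqref{z}, with $\gamma_1,\dots,\gamma_k\in \SO_3(\Q)$. Then
\[
\dim\ker(z-t\mid \cH_n)\leq C(k)
\]
for all $n\geq 0$ and all non-exceptional $t\in\C$. The number of exceptional values is bounded by an absolute constant.}
\medskip

The point of the theorem is that $C(k)$ is independent of the rotations. They may have arbitrarily large height, and they need not commute or generate a free group. There is a version for higher spheres and for number fields.

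\medskip
{\bf Theorem A'.} {\em Let $d\geq 2$, let $p$ be a prime and let $K\subset\R$ be a number field of degree at most $e$. Let $z$ be a linear combination of $k$ elements of $\SO_{d+1}(K)$, all of whose entries are integral at a common place of $K$ above $p$. Then for $n\geq 1$ and non-exceptional $t$, the kernel of $z-t$ on the spherical harmonics of degree $n$ on $S^d$ has dimension at most $C(k,d,e,p)\, n^{d-2}$.}
\medskip

The exponent $d-2$ cannot be lowered, as the fixed vectors of a plane rotation of infinite order show.

\begin{remark}
When the $\gamma_i$ share an axis, the eigenvalues of $z$ on $\cH_n$ are the terms $\sum_i c_i\zeta_i^{\,j}$, $|j|\leq n$, of a linear recurrence sequence. A bound independent of $n$ is then the Skolem--Mahler--Lech theorem. The problem of bounding the number of zeros in terms of the order of the recurrence was attacked by $p$-adic methods by van der Poorten \cite{vdP} and Robba \cite{Ro}, among others. It was solved by Schlickewei \cite{Schl} over number fields of bounded degree, and by Schmidt \cite{Schm} in general. Theorem A solves the non-commutative form of this problem for rational rotations. We do not solve it for arbitrary real rotations (see \S\ref{sec:last}), and our proof does not give a value for $C(k)$.
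\end{remark}

The bounds we know of in the non-commutative case all depend on the operator. For a self-adjoint $z$ whose rotations have algebraic entries, the equidistribution theorem of \cite{GJS} saves a logarithm over the trivial bound. In his work on Bianchi modular forms, Fu \cite{Fu} proved that a fixed non-zero element of the Iwasawa algebra of the first congruence subgroup of $\SL_2(\Z_p)$ has bounded corank on all symmetric powers. Guerrero S\'anchez and Souza \cite{GS} carried this over to finitely generated subgroups of products of copies of $\SL_2(\C)$, after passing to a subgroup of finite index. They also conjectured an analogue for all semisimple groups, with an implied constant depending on the operator.

Theorem A follows from an estimate of the shape proposed in \cite{GS}, in which this dependence is removed. Let $\bG$ be a split connected semisimple group over $\Z$, with simple roots $\alpha_1,\dots,\alpha_l$. For a dominant weight $\lambda$ let $V_\lambda$ be the irreducible representation of highest weight $\lambda$, and put $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. We call $\lambda$ \emph{essential} if no simple factor of $\bG$ acts trivially on $V_\lambda$, and we then set
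\[
\ell(\lambda)=\min\{\lambda_i:\lambda_i\neq 0\}.
\]
Fix a prime $p$ and an isomorphism $\iota:\C\simeq\bar\Q_p$, and use it to regard
\[
U=\ker\big(\bG(\bar\Z_p)\longrightarrow\bG(\bar\Z_p/p^2)\big)
\]
as a subgroup of $\bG(\C)$. It contains the principal congruence subgroup of level $p^2$ over the ring of integers of every number field.

We say that a matrix $A$ over $\C[U]$ has \emph{complexity at most $k$} if it has at most $k$ rows and $k$ columns, and each entry is a linear combination of at most $k$ group elements. If $A$ has size $a\times b$, we write $\rank(A\mid V_\lambda)$ for the rank of the map $V_\lambda^b\to V_\lambda^a$. We write $\rk(A)$ for the von Neumann rank of the map $\ell^2(\Gamma)^b\to\ell^2(\Gamma)^a$, where $\Gamma$ is any finitely generated group containing the support of $A$.

\medskip
{\bf Theorem B.} {\em There is a constant $C=C(\bG,p,k)$, independent of $\iota$, such that
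\[
\left|\frac{\rank(A\mid V_\lambda)}{\dim V_\lambda}-\rk(A)\right|\leq\frac{C}{\ell(\lambda)}
\]
for every matrix $A$ over $\C[U]$ of complexity at most $k$ and every essential weight $\lambda$.}
\medskip

Under a stronger congruence condition the constant in Theorem A can be found exactly.

\medskip
{\bf Theorem C.} {\em Let $k\geq 2$ and let $\gamma_1,\dots,\gamma_k\in\SO_3(\Q)$ be distinct rotations, all congruent to the identity modulo a prime $p>k$. Then every non-zero linear combination $z$ of them satisfies $\dim\ker(z\mid\cH_n)\leq k-1$ for all $n$.}
\medskip

Equality holds for $z=\prod_{j=1}^{k-1}(\gamma-\zeta^j)$ and $n\geq k-1$, where $\gamma\neq 1$ is such a rotation and $\zeta\neq1$ is one of its eigenvalues.

\medskip
The proof of Theorem B has two main steps.

\medskip
{\bf (I)} We realize $V_\lambda$ as a space of polynomials on the big cell of a flag variety. By Taylor's formula an element of $U$ acts as a $p$-adically convergent differential operator of infinite order. The action extends to a faithful one of the Iwasawa algebra, so the rank of $A$ as a matrix of differential operators is $\rk(A)$. Moreover, the number of independent polynomial solutions of a single differential equation is controlled by the order of its reduction. This is done in \S\ref{sec:ops}. The strategy of this step is that of Fu \cite{Fu}, who works with the affinoid enveloping algebras of Ardakov and Wadsley \cite{AW1}. The link with $\ell^2$-ranks goes back to Farkas and Linnell \cite{FL}, and is used in the same way in \cite{GS}.

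\medskip
{\bf (II)} To pass from a system to single equations one has to eliminate unknowns. If this is done in the Iwasawa algebra there is no evident control as $A$ varies, since distinct group elements lie at distance one from each other. As differential operators, however, they depend analytically on their coordinates and on $\lambda$. All pairs $(A,\lambda)$ with $A$ of bounded complexity are thus specializations of finitely many matrices over a closed polydisc. In \S\ref{sec:elim} we eliminate over the generic point of each irreducible subvariety of the polydisc, and bound the orders of the resulting operators by means of a lemma of Denef and van den Dries \cite{DD}.

\medskip
The theorems are proved in \S\ref{sec:proofs}. In \S\ref{sec:last} we show that a single finite-dimensional representation computes all $\ell^2$-ranks of a given complexity, and we discuss the case of arbitrary rotations.

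\section{Preliminary notions}\label{sec:prelim}

Throughout, $L$ denotes a finite extension of $\Q_p$ inside $\bar\Q_p$, with ring of integers $\cO$ and residue field $\mathbb F$. The word noetherian means left and right noetherian. A noetherian domain has a skew field of fractions, in which finitely many elements always have a common left denominator. The rank of a matrix over such a domain is its rank over that skew field. An injective homomorphism of noetherian domains extends to the skew fields, and hence preserves ranks.

\subsection{Iwasawa algebras and $\ell^2$-ranks}

The group $U_L=U\cap\bG(L)$ is a uniform pro-$p$ group, and in particular it is torsion-free. Let $\Lambda_L=L\otimes_\cO\cO[[U_L]]$ be the algebra of bounded $L$-valued measures on $U_L$. It is a noetherian domain \cite[Chapter 7]{DDMS}.

We need two approximation theorems. The first is due to Harris \cite{Ha} (see also \cite{BLLS}). If $G$ is a uniform group, $G_j=G^{p^j}$, and $M$ is a finitely generated $\Z_p[[G]]$-module, then $\rank_{\Z_p}(M_{G_j})/[G:G_j]$ tends to the rank of $M$.

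The second is L\"uck approximation with complex coefficients, due to Jaikin-Zapirain \cite{JZ}. Let $\Gamma_j$ be a descending chain of normal subgroups of finite index in a finitely generated group $\Gamma$, with trivial intersection. Then for every matrix $A$ over $\C[\Gamma]$, the rank of $A$ on $\C[\Gamma/\Gamma_j]$ divided by $[\Gamma:\Gamma_j]$ tends to $\rk(A)$.

\begin{proposition}\label{l2}
Let $A$ be a matrix over $L[U_L]$, regarded through $\iota$ as a matrix over $\C[U]$. Its rank over $\Lambda_L$ equals $\rk(A)$. In particular $\rk(A)$ is an integer.
\end{proposition}

\begin{proof}
We may scale $A$ to have coefficients in $\cO$. Put $G=U_L$. Harris's theorem, applied to the cokernel of $A$ over $\cO[[G]]$, shows that the rank of $A$ on $L[G/G_j]$ divided by $[G:G_j]$ tends to the rank of $A$ over $\Lambda_L$. Let $\Gamma$ be generated by the support of $A$ and let $\Gamma_j=\Gamma\cap G_j$. As $L[G/G_j]$ is free over $L[\Gamma/\Gamma_j]$, the same sequence appears in Jaikin-Zapirain's theorem.
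\end{proof}

\subsection{Differential operators of infinite order}

Let $x=(x_1,\dots,x_r)$ and $\partial=(\partial_1,\dots,\partial_r)$, with $\partial_i=\partial/\partial x_i$. Let $R=\Q_p\langle y\rangle/\mathfrak a$ be an affinoid algebra, endowed with the residue norm. Define
\[
\cD_R=\Big\{\sum_{\alpha,\beta\in\N^r}a_{\alpha,\beta}\,x^\alpha\partial^\beta\ :\ a_{\alpha,\beta}\in R,\ a_{\alpha,\beta}\to 0\Big\},
\]
where $R$ is central and the product is given by Leibniz's rule. The unit ball of $\cD_{\Q_p\langle y\rangle}$ is $p$-adically complete, and its reduction is a Weyl algebra over $\mathbb F_p[y]$. Hence this ring is noetherian, and so is its quotient $\cD_R$.

The ring $\cD_L$ is defined in the same way. Its norm $|D|=\max|a_{\alpha,\beta}|$ is multiplicative, because the Weyl algebra over $\mathbb F$ is a domain. Thus $\cD_L$ is a noetherian domain. It acts on the Tate algebra $L\langle x\rangle$. The action is faithful: if $D=\sum_\beta a_\beta(x)\partial^\beta$ and $\beta$ is minimal with $a_\beta\neq0$, then $D(x^\beta)=\beta!\,a_\beta$.

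\begin{definition}
The \emph{order} $\ord(D)$ of a non-zero $D\in\cD_L$ is the largest value of $|\beta|=\beta_1+\dots+\beta_r$ among the pairs $(\alpha,\beta)$ with $|a_{\alpha,\beta}|=|D|$.
\end{definition}

We let $\KK$ denote the completion of the fraction field of $L\langle x\rangle$ for the Gauss norm.

\subsection{Highest weight representations as spaces of polynomials}\label{sec:cell}

Let $\lambda$ be an essential weight and $\Sigma=\{i:\lambda_i\neq0\}$. Let $\theta_1,\dots,\theta_r$ be the positive roots that involve some $\alpha_i$ with $i\in\Sigma$, listed in any order. They are the roots of the unipotent radical $\bN$ of a standard parabolic subgroup. Let $\bP$ be the opposite parabolic. Multiplication $\bP\times\bN\to\bG$ is an open immersion, and the product of root subgroups
\[
n(x)=u_{\theta_1}(x_1)\cdots u_{\theta_r}(x_r)
\]
identifies affine $r$-space with $\bN$. The weight $\lambda$ extends to a character of $\bP$. Since $\lambda$ is essential, $\bP$ contains no simple factor of $\bG$.

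Let $v^\vee$ be the projection of $V_\lambda$ onto its highest weight line, viewed as a linear form. It satisfies $v^\vee(qv)=\lambda(q)v^\vee(v)$ for $q\in\bP$. To $v\in V_\lambda(L)$ we attach the polynomial
\[
f_v(x)=v^\vee(n(x)v)\in L[x].
\]
The map $v\mapsto f_v$ is injective, because $\bP\bN$ is dense in $\bG$ and $V_\lambda$ is irreducible.

For a positive root $\theta$ put $m(\theta)=\max\{\lambda_i:\alpha_i\text{ occurs in }\theta\}$. Note that $m(\theta_j)\geq\ell(\lambda)$ for all $j$.

\begin{lemma}\label{box}
Order the roots so that $m(\theta_1)\leq\dots\leq m(\theta_r)$. There is an integer $c\geq1$, depending only on $\bG$, such that
\[
\deg_{x_j}f_v<c\,m(\theta_j)\quad\text{for all $v$ and $j$},\qquad \prod_{j=1}^r m(\theta_j)\leq c\dim V_\lambda .
\]
\end{lemma}

\begin{proof}
Suppose that $x^\nu$ occurs in some $f_v$. If $e_\theta$ denotes a root vector, the linear form $v^\vee\circ e_{\theta_1}^{\nu_1}\cdots e_{\theta_j}^{\nu_j}$ is then non-zero. Hence $\kappa=\lambda-\sum_{i\leq j}\nu_i\theta_i$ is a weight of $V_\lambda$.

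Let $\Phi'$ be the root system generated by the $\alpha_i$ with $\lambda_i\leq m(\theta_j)$. It contains $\theta_1,\dots,\theta_j$. Let $w$ be the longest element of its Weyl group and $\eta$ the half-sum of its positive coroots, so that $w\eta=-\eta$. As $w\kappa$ is a weight, $\lambda-w\kappa$ is a sum of simple roots, and these lie in $\Phi'$. Therefore $-\langle\kappa,\eta\rangle=\langle w\kappa,\eta\rangle\leq\langle\lambda,\eta\rangle$, and
\[
\nu_j\leq\langle\lambda-\kappa,\eta\rangle\leq\langle\lambda,2\eta\rangle .
\]
The right-hand side is at most a constant times $m(\theta_j)$, by the definition of $\Phi'$.

For the second inequality use Weyl's formula $\dim V_\lambda=\prod_{\theta>0}\langle\lambda+\varrho,\theta^\vee\rangle/\langle\varrho,\theta^\vee\rangle$, where $\varrho$ is the half-sum of the positive roots. Each factor is at least $1$, and also at least $m(\theta)/\langle\varrho,\theta^\vee\rangle$.
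\end{proof}

\section{Group elements as differential operators}\label{sec:ops}

In this section the set $\Sigma$ and the order of the roots $\theta_j$ are fixed.

\subsection{The universal family}

Let $S$ be a $p$-adically complete flat $\Z_p$-algebra and let $g\in\bG(S)$ be congruent to $1$ modulo $p^2$. The point $n(x)g\in\bG(S\langle x\rangle)$ is congruent to $n(x)$ modulo $p^2$. Since $p$ lies in the Jacobson radical of $S\langle x\rangle$, this point belongs to the open subscheme $\bP\bN$. There is thus a unique factorization
\begin{equation}\label{fact}
n(x)\,g=q(g,x)\,n\big(x+\delta(g,x)\big),\qquad q(g,x)\in\bP(S\langle x\rangle),\quad \delta(g,x)\in S\langle x\rangle^r .
\end{equation}
It is functorial in $S$, and it satisfies $q\equiv1$ and $\delta\equiv0$ modulo $p^2$.

For $g\in U_L$ and a character $\lambda$ of $\bP$, set
\begin{equation}\label{pi}
\pi_\lambda(g)=\lambda(q(g,x))\sum_{\beta\in\N^r}\frac{\delta(g,x)^\beta}{\beta!}\,\partial^\beta .
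\end{equation}
The coefficient of $\partial^\beta$ is divisible by $p^{|\beta|}$, so $\pi_\lambda(g)$ lies in the unit ball of $\cD_L$. By Taylor's formula it sends $\varphi\in L\langle x\rangle$ to $\lambda(q(g,x))\,\varphi(x+\delta(g,x))$. The uniqueness in \eqref{fact} shows that this defines an action of $U_L$ on $L\langle x\rangle$. Since $\cD_L$ acts faithfully, $\pi_\lambda:U_L\to\cD_L^\times$ is a homomorphism. If $\lambda$ is as in \S\ref{sec:cell}, then \eqref{fact} also gives
\begin{equation}\label{equiv}
f_{gv}=\pi_\lambda(g)f_v\qquad(v\in V_\lambda(L)).
\end{equation}

\begin{proposition}\label{universal}
There are tuples of variables $w,s$ and an operator $\Pi(w,s)\in\cD_{\Q_p\langle w,s\rangle}$ with the following property. For every $L$, every $g\in U_L$ and every character $\lambda$ of $\bP$ one has
\[
\pi_\lambda(g)=\Pi(w_g,s_\lambda).
\]
Here $w_g$ has entries in $\cO$ and depends only on $g$, while $s_\lambda$ has entries in $\Z$ and depends only on $\lambda$.
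\end{proposition}

\begin{proof}
The big cell of $\bG$ relative to a Borel subgroup is a product of root subgroups and copies of $\mathbb G_m$. Take the coordinate $p^2w_i$ on each root subgroup and $1+p^2w_i$ on each copy of $\mathbb G_m$. This defines a point $g(w)\in\bG(\Z_p\langle w\rangle)$ congruent to $1$ modulo $p^2$. Every $g\in U_L$ is its value at some integral point $w_g$.

Let $q$ and $\delta$ be given by \eqref{fact} for $g(w)$, and let $\omega_1,\omega_2,\dots$ be a basis of the character group of $\bP$. Since $\omega_i(q)\equiv1$ modulo $p^2$, the series $\exp(s_i\log\omega_i(q))$ converges in $\Z_p\langle w,s,x\rangle$. Define $\Pi$ by \eqref{pi}, with $\prod_i\exp(s_i\log\omega_i(q))$ in place of $\lambda(q)$. Let $s_\lambda$ be the coordinates of $\lambda$ in the basis $\omega_i$.
\end{proof}

\subsection{Faithfulness}

The next statement is a form of the faithfulness of Verma modules over Iwasawa algebras, due to Ardakov and Wadsley \cite{AW2}; see also \cite{Ma} for parabolic subgroups and \cite{Fu} for $\SL_2$. As we need it for $p=2$ and for arbitrary $L$, we give a direct proof.

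\begin{proposition}\label{faithful}
The map $\pi_\lambda$ extends to an injective homomorphism of $L$-algebras $\Lambda_L\to\cD_L$.
\end{proposition}

\begin{proof}
If $g\equiv g'$ modulo $p^j$, then $q(g,x)\equiv q(g',x)$ and $\delta(g,x)\equiv\delta(g',x)$ modulo $p^j$. Hence $\pi_\lambda$ is continuous for the norm of $\cD_L$, and $\mu\mapsto\int\pi_\lambda(g)\,d\mu(g)$ is a homomorphism extending it. Suppose that $\mu$ lies in the kernel. Then
\begin{equation}\label{moments}
\int_{U_L}\lambda(q(g,x))\,\delta(g,x)^\beta\,d\mu(g)=0\quad\text{in }\KK,\qquad\text{for all }\beta\in\N^r .
\end{equation}

We claim that the continuous functions $g\mapsto\delta_i(g,x)\in\KK$ separate the points of $U_L$. If $\delta(g,x)=\delta(g',x)$, then $\bP n(x)g=\bP n(x)g'$. Thus $g'g^{-1}$ fixes the $\KK$-valued point $\bP n(x)$ of the flag variety $\bP\backslash\bG_L$. This point lies over the generic point, so $g'g^{-1}$ acts trivially on the flag variety. Since $\bP$ contains no simple factor, $g'g^{-1}$ lies in the finite centre of $\bG$. As $U_L$ is torsion-free, $g=g'$.

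Kaplansky's version of the Stone--Weierstrass theorem \cite{Ka} says that a unital $\KK$-algebra of continuous $\KK$-valued functions on a compact space is dense if it separates points. The function $\lambda(q(g,x))$ is continuous and nowhere zero. So \eqref{moments} implies that $\mu$ vanishes on all continuous functions $U_L\to\KK$, and $\mu=0$.
\end{proof}

\subsection{Polynomial solutions of a single equation}

\begin{proposition}\label{kernel}
Let $D\in\cD_L$ be non-zero and let $B_1,\dots,B_r$ be positive integers. The space of $f\in L[x]$ with $Df=0$ and $\deg_{x_j}f<B_j$ for all $j$ has dimension at most
\[
\ord(D)\cdot\frac{B_1\cdots B_r}{\min_jB_j}.
\]
\end{proposition}

\begin{proof}
Scale $D$ so that $|D|=1$. Let $\Omega=\{\beta\in\N^r:\beta_j<B_j\text{ for all }j\}$, and let $f_1,\dots,f_h$ be a basis of the space in question. Consider the $\KK$-linear map
\[
\Psi:\KK^\Omega\longrightarrow\KK^h,\qquad (b_\beta)_{\beta}\longmapsto\Big(\sum_{\beta\in\Omega}b_\beta\,\partial^\beta f_i\Big)_{1\leq i\leq h}.
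\]
It is surjective. Indeed, suppose that $c_1,\dots,c_h\in\KK$ satisfy $\sum_ic_i\,\partial^\beta f_i=0$ for all $\beta\in\Omega$. The same holds trivially for $\beta\notin\Omega$. So all Taylor coefficients of the polynomial $\sum_ic_if_i(X)\in\KK[X]$ at the point $X=x$ vanish. The $f_i(X)$ are linearly independent over $L$, hence over $\KK$, and so all $c_i$ are zero.

We now produce many vectors in the kernel of $\Psi$. For $\nu\in\N^r$ write $\partial^\nu D=\sum_\beta a_{\nu,\beta}(x)\partial^\beta$, with $a_{\nu,\beta}\in\cO\langle x\rangle$. Since $\partial^\nu Df_i=0$, the vector $u_\nu=(a_{\nu,\beta})_{\beta\in\Omega}$ lies in $\ker\Psi$.

Order $\N^r$ by total degree and then lexicographically. Let $\sigma$ be the largest index for which the reduction $\bar a_{0,\sigma}\in\mathbb F[x]$ is non-zero, so that $|\sigma|=\ord(D)$. By Leibniz's rule, $\bar a_{\nu,\beta}=0$ for $\beta$ larger than $\sigma+\nu$, and $\bar a_{\nu,\sigma+\nu}=\bar a_{0,\sigma}$. Hence the reductions of the vectors $u_\nu$ with $\sigma+\nu\in\Omega$ are in echelon form, and these vectors are linearly independent over $\KK$. We conclude that
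\[
h\leq\prod_jB_j-\prod_j\max(B_j-\sigma_j,0)\leq B_1\cdots B_r\sum_j\frac{\sigma_j}{B_j}.\qedhere
\]
\end{proof}

\section{Elimination in affinoid families}\label{sec:elim}

Let $R=\Q_p\langle y\rangle/\mathfrak a$. By a \emph{point} of $R$ we mean a zero $y_0$ of $\mathfrak a$ with coordinates in $\bar\Z_p$. If $L$ contains the coordinates, evaluation gives a ring homomorphism $\cD_R\to\cD_L$, which we write $D\mapsto D(y_0)$. We use three standard facts \cite{BGR}: the ring $R$ is noetherian; its ideals are closed; and an element of $R$ vanishing at every point is nilpotent.

The first lemma is the strong noetherian property of Denef and van den Dries \cite{DD}, stated for operators. It bounds the order even at points arbitrarily close to the zero locus of $D$.

\begin{lemma}\label{strong}
For every $D\in\cD_R$ there is an integer $N$ such that, at every point $y_0$ of $R$, either $D(y_0)=0$ or $\ord(D(y_0))\leq N$.
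\end{lemma}

\begin{proof}
The ideal $\mathfrak b$ generated by the coefficients $a_{\alpha,\beta}$ of $D$ is generated by finitely many of them, say $a_1,\dots,a_h$. Since $\mathfrak b$ is closed, the surjection $R^h\to\mathfrak b$ is open. As the coefficients tend to zero, all but finitely many of them have the form $\sum_ib_ia_i$ with $\|b_i\|<1$. If $D(y_0)\neq0$, then some $a_i(y_0)$ is non-zero, and each coefficient of that form satisfies
\[
|a_{\alpha,\beta}(y_0)|<\max_i|a_i(y_0)|\leq|D(y_0)|.
\]
So the norm of $D(y_0)$ is attained only within a finite set of indices that does not depend on $y_0$.
\end{proof}

\begin{lemma}\label{domain}
If $R$ is a domain, then $\cD_R$ is a noetherian domain.
\end{lemma}

\begin{proof}
Let $D,E\in\cD_R$ be non-zero. Pick a non-zero coefficient of each, and a point $y_0$ at which the product of these two coefficients does not vanish. Then $D(y_0)E(y_0)\neq0$, because $\cD_L$ is a domain. Hence $DE\neq0$.
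\end{proof}

\begin{proposition}\label{elim}
Let $\bM$ be a matrix over $\cD_{\Q_p\langle y\rangle}$. There is an integer $N$ with the following property. Let $y_0$ be a point with coordinates in some $L$, and let $\rho$ be the rank of $\bM(y_0)$ over $\cD_L$. Then there are a set $I$ of $\rho$ rows, a set $J$ of $\rho$ columns, and non-zero operators $D_j$ $(j\in J)$ and $E_i$ $(i\notin I)$ in $\cD_L$, all of order at most $N$, such that:
\begin{enumerate}
\item for each $j\in J$, some left $\cD_L$-linear combination of the rows of $\bM(y_0)$ has entry $D_j$ in column $j$ and entry $0$ in the other columns of $J$;
\item for each $i\notin I$, the $i$-th row of $\bM(y_0)$ multiplied on the left by $E_i$ is a left $\cD_L$-linear combination of the rows in $I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call an ideal $\mathfrak a\subset\Q_p\langle y\rangle$ \emph{good} if a single $N$ works for all zeros of $\mathfrak a$. We show that every ideal is good. Otherwise choose $\mathfrak a$ maximal among those which are not. It is a proper ideal. It is also prime: if $ff'\in\mathfrak a$ with $f,f'\notin\mathfrak a$, then each zero of $\mathfrak a$ is a zero of one of the good ideals $\mathfrak a+(f)$ and $\mathfrak a+(f')$.

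Put $R=\Q_p\langle y\rangle/\mathfrak a$. By Lemma \ref{domain} the ring $\cD_R$ has a skew field of fractions $Q$. Let $\rho_0$ be the rank of $\bM$ over $Q$, and choose an invertible $\rho_0\times\rho_0$ submatrix, with rows $I$ and columns $J$. Clearing left denominators in each row of its inverse gives relations of type (1) over $\cD_R$, with non-zero $D_j\in\cD_R$. Each row outside $I$ is a left $Q$-linear combination of the rows in $I$. Clearing left denominators again gives relations of type (2), with non-zero $E_i\in\cD_R$.

Choose one non-zero coefficient of each $D_j$ and each $E_i$, and let $f\in\Q_p\langle y\rangle$ be a lift of their product. Then $f\notin\mathfrak a$. Let $y_0$ be a zero of $\mathfrak a$ with $f(y_0)\neq0$. The operators $D_j(y_0)$ and $E_i(y_0)$ are non-zero, and by Lemma \ref{strong} their orders are bounded independently of $y_0$. The relations specialize at $y_0$. Those of type (1) show that $\bM(y_0)$ has rank at least $\rho_0$, and those of type (2) that it has rank at most $\rho_0$. So a single $N$ works for all such $y_0$. The remaining zeros of $\mathfrak a$ are zeros of the good ideal $\mathfrak a+(f)$. Hence $\mathfrak a$ is good, a contradiction.
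\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem B}

Let $A$ have size $a\times b$ and complexity at most $k$, and let $\lambda$ be essential. Take $\Sigma$ as in \S\ref{sec:cell}, and order the roots as in Lemma \ref{box}. There are finitely many possibilities for $a$, $b$, $\Sigma$ and the order, so we may regard them as fixed. Introduce variables $y=(c_{ijh},w_{ijh},s)$, and consider the $a\times b$ matrix over $\cD_{\Q_p\langle y\rangle}$ with entries
\[
\bM_{ij}=\sum_{h=1}^kc_{ijh}\,\Pi(w_{ijh},s).
\]
Let $N$ be the integer that Proposition \ref{elim} attaches to $\bM$. It is bounded in terms of $\bG$, $p$ and $k$.

Transport $A$ by $\iota$, and multiply it by a non-zero scalar so that its coefficients are integral. Choose $L$ so that $A$ has entries in $\cO[U_L]$. By Proposition \ref{universal} we have $\pi_\lambda(A)=\bM(y_0)$ for a point $y_0$ with coordinates in $\cO$. By Propositions \ref{faithful} and \ref{l2}, the rank of this matrix is $\rho=\rk(A)$.

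Let $W\subset L[x]$ be the space of the polynomials $f_v$. By \eqref{equiv}, $\rank(A\mid V_\lambda)$ is the rank of the map $\bM(y_0):W^b\to W^a$. Apply Proposition \ref{kernel} with $B_j=c\,m(\theta_j)$, together with Lemma \ref{box}. For every non-zero $D\in\cD_L$ of order at most $N$ we get
\begin{equation}\label{eps}
\dim\{f\in W:Df=0\}\leq\varepsilon:=c^{\,r}N\,\frac{\dim V_\lambda}{\ell(\lambda)}.
\end{equation}
Note that $D$ is not required to preserve $W$.

Take $I$, $J$, $D_j$ and $E_i$ as in Proposition \ref{elim}. Let $(f_1,\dots,f_b)\in W^b$ lie in the kernel of $\bM(y_0)$, and suppose that $f_j=0$ for all $j\notin J$. Then (1) gives $D_jf_j=0$ for all $j\in J$. By \eqref{eps} the kernel has dimension at most $(b-\rho)\dim V_\lambda+\rho\varepsilon$, so
\[
\rank(A\mid V_\lambda)\geq\rho\dim V_\lambda-\rho\varepsilon .
\]
Now let $(f_1,\dots,f_a)\in W^a$ lie in the image, and suppose that $f_i=0$ for all $i\in I$. Then (2) gives $E_if_i=0$ for all $i\notin I$. By \eqref{eps} again,
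\[
\rank(A\mid V_\lambda)\leq\rho\dim V_\lambda+(a-\rho)\varepsilon .
\]
Since $0\leq\rho\leq a\leq k$, this proves Theorem B. \qed

\subsection{Proof of Theorems A and A'}

We first pass from $U$ to groups that meet it with bounded index.

\begin{proposition}\label{index}
Let $\Gamma\subset\bG(\C)$ be finitely generated, with $[\Gamma:\Gamma\cap U]\leq m$. Let $z\in\C[\Gamma]$ be a linear combination of $k$ group elements. Then $z$ has at most $m$ exceptional values. For every other $t\in\C$ and every essential $\lambda$,
\[
\dim\ker(z-t\mid V_\lambda)\leq C\big(\bG,p,\max(k+1,m)\big)\,\frac{\dim V_\lambda}{\ell(\lambda)}.
\]
\end{proposition}

\begin{proof}
Put $\Gamma_0=\Gamma\cap U$, and write $\Gamma$ as the disjoint union of cosets $\Gamma_0g_1,\dots,\Gamma_0g_h$, with $g_1=1$ and $h\leq m$. Define an $h\times h$ matrix $A_t$ over $\C[\Gamma_0]$ by
\[
g_i(z-t)=\sum_j(A_t)_{ij}\,g_j .
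\]
It has complexity at most $\max(k+1,m)$. The map $\varphi\mapsto\big((g_j\varphi)|_{\Gamma_0}\big)_j$ is an isometry of $\ell^2(\Gamma)$ onto $\ell^2(\Gamma_0)^h$, and it carries $z-t$ to $A_t$. So the kernel of $z-t$ on $\ell^2(\Gamma)$ has von Neumann dimension $h-\rk(A_t)$ over $\Gamma_0$. By Proposition \ref{l2} this is an integer, and it is positive exactly when $t$ is exceptional. The direct sum of finitely many eigenspaces injects into $\ell^2(\Gamma_0)^h$, so there are at most $h$ exceptional values.

If $t$ is not exceptional, then $\rk(A_t)=h$. The map $v\mapsto(g_jv)_j$ embeds $\ker(z-t\mid V_\lambda)$ in the kernel of $A_t$ on $V_\lambda^h$, and Theorem B bounds the dimension of the latter.
\end{proof}

Consider the setting of Theorem A'. Let $\bG$ be the split form of $\SO_{d+1}$, and fix an isomorphism $\SO_{d+1}\simeq\bG$ over $\Q(i)$. Choose $\iota$ so that it induces the given place of $K$. Let $L$ be the compositum of all extensions of $\Q_p$ of degree at most $2e$; it is a finite extension and contains $\iota(K(i))$.

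The group $\Gamma$ generated by the rotations is carried by $\iota$ into the compact group $\SO_{d+1}(\cO)$. The image $H$ of this compact group in $\bG(L)$ depends on $\iota$ only through $\iota(i)$. As $U_L$ is open in $\bG(L)$, the index $[H:H\cap U]$ is finite. Thus $[\Gamma:\Gamma\cap U]$ is bounded in terms of $d$, $e$ and $p$.

For $n\geq1$, the harmonics of degree $n$ on $S^d$ form an irreducible representation $V_\lambda$ with $\lambda$ essential, $\ell(\lambda)\geq n$ and $\dim V_\lambda=O_d(n^{d-1})$. Theorem A' now follows from Proposition \ref{index}.

To deduce Theorem A, observe that a sum of three squares of integers is divisible by $4$ only if all three are even. Hence a rational unit vector in $\R^3$ has odd denominator, and every element of $\SO_3(\Q)$ is integral at $2$. The argument above therefore applies to all rational rotations, with $d=2$, $e=1$ and $p=2$. In this case the bound on $[\Gamma:\Gamma\cap U]$ is an absolute constant, which also bounds the number of exceptional values. The case $n=0$ is trivial. \qed

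\subsection{Proof of Theorem C}

Here no elimination is needed, and the order can be estimated by the argument used for exponential polynomials in \cite{vdP} and \cite{Ro}.

Since $p$ is odd, $\SO_3\simeq\PGL_2$ as group schemes over $\cO$, for a suitable $L$. The $\gamma_i$ become distinct M\"obius transformations congruent to the identity modulo $p$. We write them as $x\mapsto x+\delta_i(x)$, with distinct $\delta_i\in p\,\cO\langle x\rangle$. The representation $\cH_n$ becomes the space of polynomials of degree at most $2n$. On it $z$ acts by $f\mapsto\sum_i\varphi_i(x)f(x+\delta_i(x))$, where the $\varphi_i\in L\langle x\rangle$ are not all zero. In other words $z$ acts as
\[
D=\sum_{j\geq0}\frac{u_j}{j!}\,\partial^j,\qquad u_j=\sum_{i=1}^k\varphi_i\,\delta_i^{\,j}.
\]
This operator lies in $\cD_L$ because $p$ is odd. By Vandermonde's determinant, one of $u_0,\dots,u_{k-1}$ is non-zero.

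Let $v$ be the Gauss valuation, with $v(p)=1$. The sequence $u_j/p^j$ satisfies the linear recurrence with characteristic polynomial $\prod_i(X-\delta_i/p)$, which is monic with integral coefficients. So $v(u_j)-j$ attains its minimum at some $j_0\leq k-1$. Put $N=\ord(D)$. Then
\[
v(u_{j_0})-j_0+N-v(N!)\leq v(u_N/N!)\leq v(u_{j_0}/j_0!)\leq v(u_{j_0}),
\]
whence $N-v(N!)\leq k-1$. If $N\geq p$ we would have
\[
N-v(N!)\geq N-\frac{N-1}{p-1}\geq p-1\geq k .
\]
Hence $N<p$, so that $v(N!)=0$ and $N\leq k-1$. Proposition \ref{kernel} with $r=1$ completes the proof. \qed

\section{Finite determination of $\ell^2$-ranks and arbitrary rotations}\label{sec:last}

\subsection{A single representation suffices}

Because the constant in Theorem B does not depend on the matrix, one representation detects all $\ell^2$-ranks of a given complexity.

\begin{corollary}
Given $\bG$, $p$ and $k$, there is a weight $\lambda$ such that $\rk(A)$ is the integer nearest to $\rank(A\mid V_\lambda)/\dim V_\lambda$ for every matrix $A$ over $\C[U]$ of complexity at most $k$. Consequently, among such matrices of a given size, the condition $\rk(A)\leq\rho$ is defined by polynomial equations in the coefficients and in the entries of the group elements.
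\end{corollary}

\begin{proof}
Take an essential $\lambda$ with $\ell(\lambda)>2C(\bG,p,k)$, and recall from Proposition \ref{l2} that $\rk(A)$ is an integer. For an integer $\rho$, the condition $\rk(A)\leq\rho$ is then equivalent to $\rank(A\mid V_\lambda)\leq(\rho+\frac12)\dim V_\lambda$. This is the vanishing of a set of minors.
\end{proof}

The second assertion is false if $U$ is replaced by $\bG(\C)$. Indeed, $\rk(1-\gamma)<1$ holds exactly when $\gamma$ has finite order, and such elements are Zariski dense.

\subsection{Arbitrary rotations}

Rationality entered the proof of Theorem A only to place all the rotations in one compact $p$-adic group. No such group is available for algebraic rotations of unbounded degree. In view of Schmidt's theorem \cite{Schm} one may still ask the following.

\begin{question}
Does the bound $\dim\ker(z-t\mid\cH_n)\leq C(k)$ hold for all $\gamma_1,\dots,\gamma_k\in\SO_3(\R)$ and all non-exceptional $t$?
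\end{question}

For rotations about a common axis this is a question on the zeros of linear recurrence sequences, where the known uniform bounds rely on Diophantine approximation. We therefore do not expect the method of this paper to answer it on its own.

\end{document}
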